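# Holomorphic factorization and the Chern–Simons line bundle for all convex cocompact Kleinian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a convex cocompact hyperbolic 3-manifold with conformal boundary $M$. For every integer $n\ge2$ we express the Selberg zeta value $Z_M(n)$ exactly in terms of the renormalized volume, the complex length spectrum and a Reidemeister torsion of $X$. This extends the factorization formulas known for Schottky and quasi-Fuchsian groups to arbitrary topology, with no undetermined constant. We deduce explicit isometric isomorphisms between powers of the Chern–Simons line bundle and of the determinant line bundles, on every convex cocompact deformation space.

## 1. Introduction

Let $\Gamma\subset \mathrm{PSL}_2(\mathbb C)$ be torsion-free, nonelementary and convex cocompact, with domain of discontinuity $\Omega\neq\emptyset$. Put $X=\Gamma\backslash\mathbb H^3$ and $M=\Gamma\backslash\Omega$. The surface $M$ may be disconnected or compressible. Let $h_0$ be its hyperbolic metric and $K$ its canonical bundle. Set
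$$\kappa_n=6n^2-6n+1,\qquad \lambda_n=\det H^0(M,K^n),\qquad F_n(\Gamma)=\prod_{\{\gamma\}}\prod_{j\ge n}(1-q_\gamma^{\,j}).$$
Here $\{\gamma\}$ runs over the primitive conjugacy classes, and $q_\gamma$ is the multiplier, with $|q_\gamma|<1$. The critical exponent $\delta$ of $\Gamma$ is less than $2$ [Su], so $F_n$ converges absolutely for $n\geq2$. We write $Z_M(n)$ for the product of the Selberg zeta values of the components of $M$, that is, the product of the $F_n$ of their Fuchsian groups.

### 1.1. Previous results

For Schottky groups, Zograf [Zo] ($n=1$) and McIntyre–Takhtajan [MT] ($n\ge2$) factorized the determinant of the Laplacian on $n$-differentials, up to an undetermined constant. Their formulas involve $|F_n|^2$, a Gram determinant, and the Liouville action (equivalently, the renormalized volume). McIntyre–Teo [MTe] treated quasi-Fuchsian groups. These results use bases of differentials that are special to the two classes of groups.

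Guillarmou–Moroianu [GM] constructed the Chern–Simons line bundle $\mathcal L$. They deduced from Zograf's formula an explicit isometry $\lambda_1^{6}\cong\mathcal L^{-1}$ over Schottky space, and proposed extending it to all convex cocompact groups. Ichikawa [Ic] studied the Schottky case further. Eriksson–Freixas i Montplet–Wentworth [EFW] recast the theory of $\mathcal L$ in terms of Deligne pairings. On Teichmüller space an abstract isometry follows from equality of curvatures. The problem is to write it down.

For closed hyperbolic 3-manifolds, Müller [Mü2] and Park [Pa1] related Reidemeister torsion, volume and $F_n$. For cusped manifolds of finite volume see [MP, Pa2]. Park pointed out the analogy with [MT] and proposed the convex cocompact case as a generalization.

A recent preprint of H. Lee [Le] studies regularized analytic torsion of convex cocompact manifolds. I have not had access to its full text. It may overlap with the auxiliary Proposition 6.1, for which I claim no novelty.

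### 1.2. Definitions

Fix $n\ge2$ and put $m=2n-2$. Let $V=H^0(\mathbb{CP}^1,K^{1-n})$ be the space of polynomials $p(w)$ of degree at most $m$, with basis
$$v_k=\tbinom mk^{1/2}w^k,\qquad 0\le k\le m.$$
It defines a flat bundle $E$ on $X\cup M$. Evaluating a polynomial at $z\in\Omega$ gives a holomorphic bundle map $\mathrm{ev}:E|_M\to K^{1-n}$, and hence a pairing
$$H^1(X;E)\times H^0(M,K^n)\to\mathbb C,\qquad (b,\varphi)=\int_M\varphi\wedge\mathrm{ev}(b).\tag{1}$$
This pairing is perfect, and $H^p(X;E)=0$ for $p\ne1$. These facts belong to the classical theory of Eichler cohomology [Kr], and are reproved in §3.

Triangulate $X\cup M$. Let $c^p$ be the basis of $C^p(X;E)$ given by lifts of the simplices and the $v_k$. Choose $s^p\subset C^p$ such that $ds^p$ is a basis of $dC^p$. For a basis $\mathbf b$ of $H^1(X;E)$, the Reidemeister torsion is
$$\tau(X,\mathbf b)=\prod_p\det\big[\,ds^{p-1},\mathbf b^p,s^p\,/\,c^p\,\big]^{(-1)^{p+1}}\in\mathbb C^*/\{\pm1\}.$$
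Here $\mathbf b^1$ consists of cocycles representing $\mathbf b$, and the other $\mathbf b^p$ are empty. Let $(\varphi_i)$ be the basis dual to $\mathbf b$ under (1). Then
$$\mathfrak t_n(X)=\tau(X,\mathbf b)\,\textstyle\bigwedge_i\varphi_i\ \in\lambda_n$$
is independent of all choices, up to sign.

We give $\lambda_n$ the norm induced by the Petersson product
$$\langle\varphi,\psi\rangle=2^{2n-1}\int_M\varphi\,\overline\psi\,\rho^{1-n}\,dx\,dy,\qquad h_0=\rho|dz|^2.\tag{2}$$

Near infinity the metric of $X$ has the form $dt^2+h_t$ on $M\times[t_0,\infty)$, with $4e^{-2t}h_t\to h_0$ [Ep, KS]. Let $X_T$ be the complement of $\{t>T\}$, and put
$$V_R(X)=\lim_{T\to\infty}\Big(\mathrm{Vol}(X_T)-2\pi|\chi(M)|\int_0^T\cosh^2t\,dt\Big).$$
This vanishes for Fuchsian groups. The boundary defining function of [GM] is $2e^{-t}$, so their renormalized volume is $V_R+\pi|\chi(M)|\log2$.

### 1.3. New results

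**Theorem A.** *For every $\Gamma$ as above and every integer $n\ge2$,*
$$Z_M(n)=\exp\Big(\frac{6n^2-6n+1}{3\pi}V_R(X)\Big)\;|F_n(\Gamma)|^2\;\|\mathfrak t_n(X)\|^2 .$$

By [DP, Sa], the determinant of the Laplacian on $n$-differentials equals $Z_M(n)$ times a constant depending only on $n$ and the topology of $M$. So Theorem A is a factorization of this determinant. We normalize the Quillen metric on $\lambda_n$ by $\|\cdot\|_Q^2=\|\cdot\|^2/Z_M(n)$.

Let $\mathcal T_X$ be the deformation space of $X$. By [GM], the holomorphic Hermitian line bundle $\mathcal L\to\mathcal T_X$ has the holomorphic section
$$s_X=\exp\big(V_R/\pi+2\pi i\,\mathrm{CS}\big),\qquad \|s_X\|=e^{V_R/\pi}.$$
It is a constant multiple of their section $e^{2\pi i\,\mathrm{CS}^{\mathrm{PSL}_2(\mathbb C)}}$.

Mumford's isomorphisms $\lambda_n\cong\lambda_1^{\kappa_n}$ are isometries for the Quillen metrics, up to topological constants [De]. Since $2\kappa_3-\kappa_4=1$, they identify $\lambda_1$ with $\lambda_3^2\otimes\lambda_4^{-1}$. We rescale the Quillen metric of $\lambda_1$ by the constant that makes this identification isometric. Put
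$$\sigma_n=F_n\mathfrak t_n\quad(n\ge2),\qquad \sigma_1=\sigma_3^{2}\otimes\sigma_4^{-1}.$$

**Theorem B.** *For every $X$ as above and every $n\geq1$, the assignment $\sigma_n^{6}\mapsto s_X^{-\kappa_n}$ is an isometric isomorphism of holomorphic Hermitian line bundles $\lambda_n^{6}\to\mathcal L^{-\kappa_n}$ over $\mathcal T_X$.*

For a handlebody and $n=1$ this is the isomorphism of [GM], up to a constant. Even in that case, our products converge on the whole deformation space, whereas Zograf's product requires $\delta<1$.

Let $\ell_0$ be the smaller of the systoles of $X$ and $M$. Both $\log Z_M(n)$ and $\log|F_n|$ are $O(e^{-n\ell_0})$. Theorem A therefore gives an infinite-volume version of Müller's asymptotic formula.

**Corollary C.** *As $n\to\infty$,*
$$\log\|\mathfrak t_n(X)\|=-\frac{6n^2-6n+1}{6\pi}V_R(X)+O(e^{-n\ell_0}).$$

### 1.4. Method

We show that
$$\mathcal I(X)=\log\|\mathfrak t_n(X)\|+\frac{\kappa_n}{6\pi}V_R(X)+\log|F_n(\Gamma)|$$
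depends only on the Riemann surface $M$, and then evaluate it on Fuchsian manifolds.

The main tool is a mapping cone which couples the de Rham complex of $X_T$ to the Dolbeault complex of $K^{1-n}$. Comparing torsions through a cone is an idea from the theory of relative torsion [BFK]. The key point is that our cone has a spectral gap uniform in $T$.

We allow $X$ to be a finite disjoint union, and $\mathcal I$ is then additive. Constants $c,C>0$ may depend on $X$ and $n$, but not on $T$. The symbol $C(M,T)$ denotes a real number depending only on $M$, $T$ and $n$.

## 2. The geometry of $E$

Declare $(v_k)$ orthonormal at the point $(0,1)$ of upper half-space. This inner product is $\mathrm{SU}(2)$-invariant. It therefore extends to an invariant Hermitian metric on $\mathbb H^3\times V$, which descends to $E$ and induces a flat metric on $\det E$.

The invariant symmetric form $B(w^k,w^l)=(-1)^k\binom mk^{-1}\delta_{k+l,m}$ gives a flat isometry $E\cong E^*$. It satisfies
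$$B(p,(w-z)^m)=p(z),\qquad \det B(v_k,v_l)=\pm1.\tag{3}$$

**Lemma 2.1.** *On a hyperbolic 3-manifold, compactly supported $E$-valued forms satisfy*
$$\|d\alpha\|^2+\|d^*\alpha\|^2\ge(n-1)^2\|\alpha\|^2.$$

*Proof.* Write $d=d'+d''$, where $d'$ comes from the metric connection and $d''=\sum e^i\wedge J_i$ in an orthonormal coframe. The $J_i$ are the Hermitian spin matrices of spin $J=n-1$. The Matsushima–Murakami formula [MM] says that the Laplacian of $d$ is the sum of those of $d'$ and $d''$. The first is nonnegative.

The second equals $J(J+1)$ on 0-forms. On 1-forms it is
$$\alpha_i\mapsto J(J+1)\alpha_i+\textstyle\sum_j[J_i,J_j]\alpha_j .$$
On the summands of spin $J+1$, $J$ and $J-1$, its eigenvalues are $J^2$, $J^2+J+1$ and $(J+1)^2$. The Hodge star gives the remaining degrees. ∎

### The ends

The map
$$p_0(z,t)=\Big(\frac{z(1+e^{-2t})}{1+e^{-2t}|z|^2},\ \frac{e^{-t}(1-|z|^2)}{1+e^{-2t}|z|^2}\Big)$$
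is an $\mathrm{Aut}(\mathbb D)$-equivariant diffeomorphism $\mathbb D\times\mathbb R\to\mathbb H^3$. It pulls the hyperbolic metric back to $g^0=dt^2+\cosh^2t\,h_0$.

Uniformize a component of $M$ by $\mathbb D$. Let $f:\mathbb D\to\Omega$ be the developing map and $Q$ its Schwarzian. Let $G(z)$ be the Möbius map with the same 2-jet as $f$ at $z$. Differentiating
$$f(w)=G(z)\big(w+\tfrac16Q(z)(w-z)^3+\cdots\big)$$
in $z$ gives
$$G^{-1}dG=\omega_Q:=\tfrac12Q(z)(w-z)^2\partial_w\otimes dz .$$

Epstein's parametrization of the end [Ep] is $(z,t)\mapsto G(z)p_0(z,t)$. The gauge transformation $G$ identifies $E$ isometrically with the corresponding bundle of the Fuchsian end, and preserves $\mathrm{ev}$. In this gauge, the flat connection and the Riemannian metric are
$$\nabla=\nabla^0+\omega_Q,\qquad g(v,v)=|v+\omega_Q(v)^\#|^2_{g^0}.\tag{4}$$
Here $\nabla^0$ is the Fuchsian flat connection, and $\#$ denotes the value of a Killing field at the given point.

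Move a point of $M$ to $z=0$, conjugate by $w\mapsto e^Tw$, and use the coordinates $\zeta=e^Tz$ and $t'=t-T$. Then $p_0$ converges in $C^\infty_{loc}$ to $(\zeta,t')\mapsto(\zeta,e^{-t'})$, and $\omega_Q$ becomes
$$\tfrac12e^{-2T}Q(e^{-T}\zeta)(w-\zeta)^2\partial_w\otimes d\zeta.$$
Since $M$ is compact, this proves two facts.

**(E1)** $\omega_Q$ and all its covariant derivatives are $O(e^{-2t})$.

**(E2)** Near any point of $\partial X_T$, the data $(g,E,\nabla,\mathrm{ev})$ converge in $C^\infty_{loc}$, uniformly in the point, to the following *horoball model*. The manifold is $\mathbb C\times(-\infty,0]$ with metric $dt^2+e^{2t}|dz|^2$. The bundle has the orthogonal frame $e_k=(w-z)^k$, with
$$|e_k|^2=\tbinom mk^{-1}e^{(m-2k)t},\qquad\nabla e_k=-k\,dz\otimes e_{k-1},\qquad \mathrm{ev}(e_k)=\delta_{k0}.\tag{5}$$

Trivialize $E$ along the $t$-lines by flat parallel transport. Fix a smooth nondecreasing function $\beta:(-\infty,0]\to(-\infty,0]$ that equals $t$ for $t\le-1$ and is constant near $0$. On $X_T$, replace the metrics of $M$ and $E$ at level $t$ by those at level $T+\beta(t-T)$. Make the same change in the horoball model.

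The new metrics are products near the boundary, and (E1) and (E2) still hold. The metric on $\det E$ is still flat, and $B$ is still an isometry. Operators on $X_T$ will use these modified metrics. The quantity $\mathrm{Vol}(X_T)$ and operators on the complete manifold $X$ will use the hyperbolic metric.

## 3. The cone and its spectral gap

Equip $M$ and $K^{1-n}$ with the metrics induced by $h^T=\frac14e^{2T}h_0$. Let $\Box$ be the Dolbeault Laplacian on $\Omega^{0,\bullet}(M,K^{1-n})$. Fix $\phi\in C_c^\infty(-2,-1)$ of integral $1$, and define
$$r\alpha=\int\phi(t-T)\,\mathrm{ev}\big(\alpha|_{M\times\{t\}}\big)^{0,\bullet}\,dt .$$
This is a chain map $\Omega^\bullet(X_T;E)\to\Omega^{0,\bullet}(M,K^{1-n})$. It is bounded on $L^2$ uniformly in $T$.

Fix a real even Schwartz function $f_0$ with $f_0(0)=1$ and compactly supported Fourier transform. Put $S=f_0(\sqrt\Box)$. By finite propagation speed and elliptic estimates, $Sr$ has a kernel that is uniformly bounded in $C^\infty$ and supported at bounded distance from the diagonal. Define
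$$\mathcal C_T^p=\Omega^p(X_T;E)\oplus\Omega^{0,p-1}(M,K^{1-n}),\qquad \mathbf d(\alpha,\mu)=(d\alpha,\ Sr\alpha-\bar\partial\mu).$$
Let $A_T$ be the Laplacian of the maximal $L^2$ extension of this complex. This amounts to imposing absolute boundary conditions on $\alpha$.

**Proposition 3.1.** *There is $c>0$ such that $A_T\ge c$ for all large $T$.*

*Proof.*

**Step 1: removing $S$.** The Laplacian of a Hilbert complex is at least $c$ exactly when every closed element $a$ has a primitive of norm at most $c^{-1/2}\|a\|$. So a uniform gap is preserved by isomorphisms of complexes that are uniformly bounded together with their inverses.

The operator $k=\bar\partial^*\Box^{-1}(1-S)$ has norm at most $\sup_{\lambda>0}|1-f_0(\lambda)|/\lambda$, and $1-S=\bar\partial k+k\bar\partial$. Thus $(\alpha,\mu)\mapsto(\alpha,\mu+kr\alpha)$ is such an isomorphism from the cone of $Sr$ to the cone of $r$. For the rest of this proof we take $S=1$.

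Put $\mathcal E(a)=\|\mathbf da\|^2+\|\mathbf d^*a\|^2$. It suffices to bound $\mathcal E$ from below on smooth $a=(\alpha,\mu)$ with $\iota_{\partial_t}\alpha=0$ on the boundary.

Suppose $\sum\eta_i^2=1$, with each $\eta_i$ independent of $t$ on the collar $T-2\le t\le T$. Let $\eta_i$ act on $\mu$ through its boundary value. Then $\eta_i$ commutes with $r$, and the usual localization identity gives
$$\mathcal E(a)\ge\sum_i\mathcal E(\eta_ia)-C\Big(\sup\sum_i|d\eta_i|^2\Big)\|a\|^2.\tag{6}$$

**Step 2: the horoball model.** Take the Fourier transform in $z$, using the frame $e_k$. For each $\xi\in\mathbb C$ we obtain a complex $\mathbf d_\xi$ in the variable $t\le0$, with quadratic form $\mathcal E_\xi$. We claim that $\mathcal E_\xi\ge c_0>0$ on compactly supported elements, uniformly in $\xi$.

*(i) Frequencies away from zero.* The contraction $\iota$ with $\partial_{\bar z}$ is bounded, because $|\partial_{\bar z}|\le Ce^t\le C$. It commutes with $r$. Put $h(\alpha,\mu)=(\iota\alpha,-\iota\mu)$. By (5) and Cartan's formula, $\mathbf dh+h\mathbf d=\partial_{\bar z}$. At frequency $\xi$ this is a scalar of modulus $|\xi|/2$. Pairing with $a$ gives
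$$\mathcal E_\xi(a)\ge c|\xi|^2\|a\|^2.$$

*(ii) Frequency zero.* By (5), the complex is the orthogonal sum of three kinds of subcomplexes. In each, $b\in\{0,1\}$ and the coefficients are forms in $t$.

- The span of $e_k\,d\bar z^b$ and $e_{k-1}\,dz\wedge d\bar z^b$, for $1\le k\le m$. These two vectors have proportional norms. The subcomplex is therefore the cone of a bounded isomorphism, and is exact.
- The span of $e_m\,dz\wedge d\bar z^b$. Up to equivalence of norms, this is $\partial_t$ on $L^2(e^{\nu t}dt)$ with $\nu=-m-2b<0$. It has the bounded inverse $\int_{-\infty}^t$.
- The span of $e_0\,d\bar z^b$, together with the Dolbeault component of degree $b$. This is the map $y\mapsto(y',\int\phi y)$ from $L^2(e^{\nu t}dt)$ to $L^2(e^{\nu t}dt)\oplus\mathbb C$, with $\nu=m+2-2b>0$. The operator $\int_t^0$ is bounded and the constants are square integrable, so this map is bijective.

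The two integral operators are bounded by Young's inequality, after conjugation by $e^{\nu t/2}$. Hence the complex is exact, and $\mathcal E_0\ge c_1$ for some $c_1\in(0,1]$.

*(iii) Small frequencies.* Choose $\eta_1(t)^2+\eta_2(t)^2=1$, with $\eta_1=1$ on $[-L,0]$, $\eta_1=0$ for $t\le-2L$, and $|\eta_i'|\le C/L$. Apply Lemma 2.1 to the quotient of the horoball by a lattice for which the frequency $\xi$ is periodic. This gives $\mathcal E_\xi(\eta_2a)\ge\|\eta_2a\|^2$.

On the support of $\eta_1$, the operator $\mathbf d_\xi-\mathbf d_0$ has norm at most $C|\xi|e^{2L}$. Choose first $L$ large and then $|\xi|$ small. Then (ii) and (6) give $\mathcal E_\xi\geq c_1/4$.

Together with (i), this proves the claim. By Plancherel, $\mathcal E\ge c_0$ in the model.

**Step 3: the manifold $X_T$.** Use the cutoffs $\eta_i(t-T)$ above. Lemma 2.1 applies to $\eta_2a$.

Put $L'=Le^{2L}$. For large $T$, the surface $(M,h^T)$ is almost Euclidean at scale $L'$. It therefore has a partition $\sum\psi_j^2=1$ subordinate to balls of radius $L'$, with $\sum|d\psi_j|^2\le C/L'^2$. The error in (6) for the partition $\{\eta_2,\eta_1\psi_j\}$ is at most $CL^{-2}\|a\|^2$.

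Each $\eta_1\psi_ja$ is supported in a set of size independent of $T$. On that set, the coefficients of $\mathbf d$ and $\mathbf d^*$ converge to those of the model, by (E2). The model satisfies Gaffney's inequality $\|a\|_{H^1}^2\le C(\mathcal E(a)+\|a\|^2)$ there. Hence, for large $T$ and all $j$,
$$\mathcal E(\eta_1\psi_ja)\ge\tfrac12c_0\|\eta_1\psi_ja\|^2.$$
Choosing $L$ large and then $T$ large finishes the proof. ∎

In particular the cone is acyclic, so $\mathrm{ev}_*:H^p(X;E)\to H^p(M,K^{1-n})$ is an isomorphism for every $p$. Serre duality now gives the statements made after (1).

## 4. The torsion of the cone

Let $N$ be the degree operator. For a graded Laplacian $A$, put
$$\Theta(A;u)=\mathrm{Str}(Ne^{-uA})=\sum_p(-1)^pp\,\mathrm{Tr}\,e^{-uA_p}.$$
Define, by meromorphic continuation,
$$\mathcal M[\theta]=\frac12\frac d{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^\infty u^{s-1}\theta(u)\,du .$$
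The logarithm of the analytic torsion is $\mathcal M[\Theta(A;\cdot)-\Theta(A;\infty)]$.

We use the Cheeger–Müller theorem for manifolds with boundary [BM], which extends [Mü1]. Suppose the metrics are products near the boundary and the metric on $\det E$ is flat. Then the analytic torsion with absolute boundary conditions equals the modulus of the Reidemeister torsion, taken in an orthonormal basis of harmonic forms, times a universal power of $2^{\mathrm{rk}(E)\chi(\partial X_T)}$.

**Proposition 4.1.** $\mathcal M[\Theta(A_T;\cdot)]=\log\|\mathfrak t_n(X)\|+C(M,T)$.

*Proof.* Let $\Pi$ and $\Pi'$ be the harmonic projections of the de Rham and Dolbeault complexes, and let $\Delta$ be the absolute Laplacian of $X_T$. Put $R_1=Sr$ and $R_0=\Pi'R_1\Pi$. The smoothing operator
$$k=\bar\partial^*\Box^{-1}R_1+\Pi'R_1d^*\Delta^{-1}$$
satisfies $R_1-R_0=\bar\partial k+kd$.

Let $\mathbf d_s$ be the cone differential of $R_0+s(R_1-R_0)$, and $A_s$ its Laplacian. Put $\hat k(\alpha,\mu)=(0,k\alpha)$. Then $\mathbf d_s=(1+s\hat k)\mathbf d_0(1+s\hat k)^{-1}$. So all these complexes are acyclic, and $\partial_s\mathbf d_s=[\hat k,\mathbf d_s]$. Since the supertrace vanishes on supercommutators,
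$$\partial_s\Theta(A_s;u)=-2u\,\mathrm{Re}\,\mathrm{Str}\big([\hat k,\mathbf d_s]\mathbf d_s^*e^{-uA_s}\big)=u\,\partial_u\mathrm{Str}\big((\hat k+\hat k^*)e^{-uA_s}\big).$$
Hence $\partial_s\mathcal M[\Theta(A_s;\cdot)]=-\frac12\mathrm{Str}(\hat k+\hat k^*)$. This vanishes, because $\hat k$ is trace class and off-diagonal.

At $s=0$ the cone is the orthogonal sum of three complexes:

- the nonharmonic part of the de Rham complex;
- the shifted nonharmonic part of the Dolbeault complex;
- the map $\mathrm{ev}_*$ between harmonic forms, placed in degrees $1$ and $2$.

Let $\mathbf b$ be an orthonormal basis of harmonic 1-forms. The three contributions are, respectively,
$$\log|\tau(X,\mathbf b)|+C(M,T),\qquad C(M,T),\qquad-\log|\det\mathrm{ev}_*|.$$
Serre duality is isometric up to a scalar depending only on $T$ and $n$. So $-\log|\det\mathrm{ev}_*|=\log\|\bigwedge\varphi_i\|+C(M,T)$, where $(\varphi_i)$ is dual to $\mathbf b$. ∎

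## 5. A heat kernel lemma

We consider self-adjoint graded operators $A=P+R$ on a complete 3-manifold without boundary, or on its disjoint union with a surface. Distances to the surface are measured by identifying it with a hypersurface that has a uniform collar. We assume the following, with uniform constants.

- The manifolds and Hermitian bundles have bounded geometry.
- $P$ is of Laplace type, with coefficients bounded in $C^\infty$.
- $R$ has a kernel bounded in $C^\infty$ and supported at bounded distance from the diagonal.

Let $H_A(u,x)$ be the density $\mathrm{str}\big(Ne^{-uA}(x,x)\big)$. We write $\theta=\mathcal O(\varepsilon)$ if, for all $u>0$,
$$\theta(u)=\sum_{j=0}^3a_ju^{-j/2}+\theta_1(u),\qquad|a_j|\le C\varepsilon,\qquad|\theta_1(u)|\le C\varepsilon\, u^{1/2}e^{Cu}.$$

**Lemma 5.1.** *Fix $b>0$ and $d_0>0$.*

*(a) If two such operators are isomorphic on balls of large radius $\varrho$ about $x$ and $x'$, then $H_A(\cdot,x)-H_{A'}(\cdot,x')=\mathcal O(e^{-b\varrho})$.*

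*(b) Let $A_s$, $0\le s\le1$, be a smooth family whose data have $j$-th $s$-derivatives of size $O(\varepsilon^j)$ in $C^\infty$, for $j=1,2$. Then*
$$H_{A_1}-H_{A_0}-\partial_sH_{A_s}|_{s=0}=\mathcal O(\varepsilon^2).$$
*The derivative at $s=0$ is a convergent sum of real-linear functionals of the first variation of the data. Each is continuous in $C^\infty_{loc}$ and natural under isomorphisms.*

*(c) For $u\le1$ and $d(x,y)\ge d_0$, we have $|e^{-uA}(x,y)|\le Cu\,e^{-b\,d(x,y)}$.*

*Proof.* We follow the construction in [BGV, §§2.4–2.7]. Let $U_u$ be the canonical heat parametrix of $P$, of high order. Cut it off by fixed functions of $u$ and $d(x,y)$, so that it vanishes for $u\geq1$ and for $d(x,y)$ larger than a small constant less than $d_0$. Its kernel has bounded $L^1$ norm in each variable.

Consequently $Y_u=(\partial_u+P)U_u+RU_u$ has a bounded kernel, supported at bounded distance from the diagonal. The same bounds hold for $j$-th $s$-derivatives with a factor $\varepsilon^j$, since differentiating the Gaussian only produces powers of $d(x,y)^2/u$.

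The heat kernel is the Volterra series
$$e^{-uA}=U_u+\sum_{k\ge1}(-1)^k(U*Y^{*k})_u .$$
The $k$-th term is bounded by $(Cu)^k/k!$, and its $j$-th $s$-derivative by $\varepsilon^j(Cu)^k/k!$. It vanishes for $d(x,y)>C(k+1)$, and it depends only on the data within that distance of $x$. On the diagonal, $U_u$ is the time cutoff times $u^{-\dim/2}$ times a polynomial in $u$ with local coefficients.

Taylor's formula now gives (b). Statements (a) and (c) follow from
$$\sum_{k\ge1,\ C(k+1)\ge\varrho}\frac{(Cu)^k}{k!}\le C_b\,u\,e^{C_bu-b\varrho}.\qquad∎$$

## 6. The complete manifold

Let $\Delta_X$ be the Hodge Laplacian of $(X,E)$, and write $H_X=H_{\Delta_X}$.

**Proposition 6.1.** *As $T\to\infty$,*
$$\mathcal M\Big[\int_{X_T}H_X\Big]=-\frac{\kappa_n}{6\pi}\mathrm{Vol}(X_T)-\log|F_n(\Gamma)|+o(1).$$

*Proof.* Let $k_u$ be the heat kernel on $\mathbb H^3$, and write $H_X$ as a sum over $\Gamma$.

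*Convergence.* Choose $s$ with $\max(1,\delta)<s<n$. We claim that, for $d(x,y)$ bounded away from zero,
$$|k_u(x,y)|\le C\min(u,1)\,e^{-cu}e^{-s\,d(x,y)}.\tag{7}$$
For $u\le1$ this is Lemma 5.1(c).

For a bounded Lipschitz function $\psi$ with $|d\psi|\le s-1$, Lemma 2.1 gives
$$\mathrm{Re}\langle\Delta\alpha,e^{2\psi}\alpha\rangle\ge\big((n-1)^2-(s-1)^2\big)\|e^\psi\alpha\|^2 .$$
Apply this to the heat flow from time $1/2$, taking for $\psi$ truncations of $(s-1)d(\cdot,y)$. We obtain
$$\|e^{(s-1)d(\cdot,y)}k_u(\cdot,y)\|_{L^2}\le Ce^{-cu}\qquad(u\ge1/2).$$
The norm $|k_u(x,y)|$ depends only on $d=d(x,y)$. There are at least $ce^{2d}$ disjoint unit balls centred on the sphere of radius $d$ about $y$. So the $L^2$ norm of $k_u(\cdot,y)$ on each of them is at most $Ce^{-cu-sd}$. Interior parabolic estimates give (7) for $u\geq1$.

If $\gamma$ has translation length $\ell$ and $x$ is at distance $\varrho$ from its axis, then
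$$\cosh d(x,\gamma x)\ge(\cosh\ell-1)\cosh^2\varrho.$$
Let $\gamma_0$ generate the centralizer of $\gamma$. Since $s>1$ and $\ell$ is bounded below,
$$\int_{\langle\gamma_0\rangle\backslash\mathbb H^3}e^{-s\,d(x,\gamma x)}dx\le C\ell e^{-s\ell}.$$
This is summable over conjugacy classes, because $s>\delta$. Hence the sum of the terms with $\gamma\ne1$ is absolutely integrable over $(0,\infty)\times X$ for the measure $u^{-1}du\,dx$. In these terms we may let $T\to\infty$ and group by conjugacy classes.

*Evaluation.* We use the standard formulas for the terms of the Selberg trace formula [Wa, Fr, Mü2]. They concern only $\mathbb H^3$ and its cyclic quotients. Let $\nu_p(j)$ be the multiplicity of the rotation weight $j$ in $\Lambda^p\mathbb C^3\otimes V$, and put $a_j^2=1-j^2+2n(n-1)$. On $p$-forms, the identity term is
$$\mathrm{tr}\,k_u(x,x)=\sum_j\nu_p(j)\int_{\mathbb R}e^{-u(\lambda^2+a_j^2)}\frac{\lambda^2+j^2}{4\pi^2}\,d\lambda .$$
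The integrated term of $\gamma=\gamma_0^k$, with multiplier $q=e^{-\ell+i\vartheta}$, is
$$\frac\ell k\,\frac{|q|}{|1-q|^2}\,\frac{e^{-\ell^2/4u}}{\sqrt{4\pi u}}\sum_j\nu_p(j)e^{ij\vartheta}e^{-ua_j^2}.$$
The sum $\sum_p(-1)^pp\,\nu_p(j)$ equals $1$ for $j=\pm n$, equals $-1$ for $j=\pm(n-1)$, and vanishes otherwise. Also $a_n=n-1$ and $a_{n-1}=n$.

Applying $\mathcal M$ to the $\lambda$-integral gives $\frac1{4\pi}(a_j^3/3-j^2a_j)$. So the identity contributes, per unit volume,
$$\frac1{2\pi}\Big(\frac{(n-1)^3-n^3}3-n^2(n-1)+n(n-1)^2\Big)=-\frac{\kappa_n}{6\pi}.$$
Next,
$$\int_0^\infty\frac{e^{-\ell^2/4u-a^2u}}{\sqrt{4\pi u}}\,\frac{du}u=\frac{e^{-a\ell}}{\ell}.$$
So the class of $\gamma_0^k$ contributes
$$\frac1k\,\frac{\mathrm{Re}(q^n-q^n\bar q)}{|1-q|^2}=\frac1k\,\mathrm{Re}\frac{q^n}{1-q}.$$
Summing over $k\ge1$ and over primitive classes gives $-\log|F_n(\Gamma)|$. ∎

## 7. Two manifolds with the same conformal boundary

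Put
$$\theta_T(u)=\Theta(A_T;u)-\int_{X_T}H_X(u,\cdot).$$
By Propositions 4.1 and 6.1,
$$\mathcal M[\theta_T]=\mathcal I(X)+C(M,T)+o(1).\tag{8}$$
Let $X'$ have the same conformal boundary $M$ as $X$. We mark its associated objects with a prime.

**Lemma 7.1.** $\theta_T-\theta_T'=\mathcal O(e^{-T})$.

*Proof.* We first remove the boundary. Let $D_T$ be the double of $X_T$, with the doubled bundle and Hodge Laplacian $\Delta_D$. Let $\hat A_T$ be the Laplacian of the cone of the chain map
$$\alpha\mapsto 2^{-1/2}S(r\alpha_++r\alpha_-),$$
where $\alpha_\pm$ are the restrictions of $\alpha$ to the two halves. Splitting forms into even and odd parts gives
$$\hat A_T\cong A_T\oplus\Delta^{rel},\qquad\Delta_D\cong\Delta^{abs}\oplus\Delta^{rel}.$$
The Hodge star and $B$ identify $\Delta_p^{rel}$ with $\Delta^{abs}_{3-p}$. By the McKean–Singer formula, $\Theta(\Delta^{rel})=\Theta(\Delta^{abs})-3\chi(X;E)$. Therefore
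$$\theta_T=\int_{D_T\sqcup M}H_{\hat A_T}-\frac12\int_{D_T}H_{\Delta_D}-\int_{X_T}H_X+\frac32\chi(X;E).\tag{9}$$
Here $\chi(X;E)=(2n-1)\chi(M)/2$ depends only on $M$. Lemma 5.1 applies uniformly to all three operators. The domains of integration have volume $O(e^{2T})$.

*The inner region.* Consider $X_{7T/8}$ and its mirror image. Lemma 5.1(a), with $\varrho=T/10$ and $b=30$, shows that the three densities agree there up to $\mathcal O(e^{-3T})$. Their total coefficient in (9) is $2-1-1=0$. So this region contributes $\mathcal O(e^{-T})$.

*The outer region.* Let $x$ be a point with $7T/8\le t\le T$, or a point of the surface $M$. The ball of radius $T/10$ about $x$ lies in $\{t>3T/4\}$. Its projection to $M$ has $h_0$-diameter $O(Te^{-3T/4})$. It therefore lifts isomorphically to the universal cover of the end, or of its double. We may assume that $x$ lies over $z=0$.

Let $\psi(t)$ be a translate of a fixed cutoff, equal to $0$ for $t\le3T/4-1$ and to $1$ for $t\ge3T/4$. On $\mathbb D\times\mathbb R$, take the metric and connection (4) with $\omega_Q$ replaced by $s\psi\,\omega_Q$, for $0\le s\le1$. Build the three operators from these data by the same procedure as before. The connection need not be flat, but the formula $\mathbf d\mathbf d^*+\mathbf d^*\mathbf d$ still defines operators of the type considered in §5.

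Let $H_s$ be the density at $x$ of any one of these operators. By Lemma 5.1(a), the corresponding density in (9) is $H_1+\mathcal O(e^{-3T})$. By (E1), Lemma 5.1(b) applies with $\varepsilon=e^{-3T/2}$, and gives
$$H_1=H_0+\partial_sH_s|_{s=0}+\mathcal O(e^{-3T}).$$

The middle term vanishes. Indeed, it is real-linear in $Q$. Rotations of $\mathbb D$ fix $x$ and preserve the data at $s=0$. So this term is unchanged when $Q(z)$ is replaced by $e^{2i\vartheta}Q(e^{i\vartheta}z)$. The average of these functions over $\vartheta$ is zero, because $Q$ is holomorphic. Lemma 5.1(b) allows us to average term by term.

Finally, $H_0$ depends only on $T$, $u$ and the height of $x$. So, up to $\mathcal O(e^{-T})$, the outer region contributes the same amount for $X$ as for $X'$. ∎

**Lemma 7.2.** *There is $c>0$ such that, for every $\epsilon\in(0,1)$, all $u\ge1$ and all large $T$,*
$$|\theta_T(u)-\theta_T'(u)|\le C_\epsilon\, e^{\epsilon T-cu}.$$

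*Proof.* Let $(A,A')$ be either $(A_T,A_T')$ or $(\Delta_X,\Delta_{X'})$, in a fixed degree. In the first case we view the operators as acting on even sections over the doubles, and put $\Lambda=1$. In the second case $\Lambda$ is the indicator function of $X_T$ or $X'_T$. In both cases $A,A'\ge c$, by Proposition 3.1 and Lemma 2.1. We must estimate
$$\mathrm{Tr}(\Lambda e^{-uA}\Lambda)-\mathrm{Tr}(\Lambda e^{-uA'}\Lambda).\tag{10}$$

Write $\|\cdot\|_p$ for Schatten norms. In dimension at most $3$, the embedding $H^4\to L^2$ on a unit ball is trace class. Interpolating with the operator norm, we find that if $U$ is covered by $N_U$ unit balls, then
$$\|1_UL\|_p\le C N_U^{1/p}\,\|L\|_{L^2\to H^4}.\tag{11}$$
By elliptic estimates, $e^{-A/4}$ and $e^{-A'/4}$ are uniformly bounded from $L^2$ to every Sobolev space.

Use (4) to identify the ends and bundles of $X$ and $X'$. Fix a cutoff $\eta$ supported in the ends and equal to $1$ for $t\ge t_0+1$. Let $I$ be multiplication by $\eta$ followed by this identification, mapping sections over $X'$ to sections over $X$. Let $I'$ be the analogous map in the other direction. Both act as the identity on the Dolbeault summand.

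Put $W=AI-IA'$. By (E1), $W$ is the sum of a second-order differential operator with coefficients $O(e^{-2t})$ and an operator of bounded propagation near $t=T$ with kernel $O(e^{-2T})$. These bounds hold in $C^\infty$, and also for the formal adjoint of $W$.

Choose $p'=2/\epsilon$, and let $p>1$ be the conjugate exponent. The shell $j\le t\le j+1$ is covered by $O(e^{2j})$ unit balls. So (11) gives
$$\|We^{-A'/4}\|_p+\|e^{-A/4}W\|_p\le C\sum_{j\ge0}e^{-2j+2j/p}\le C_\epsilon,$$
$$\|\Lambda e^{-A/4}\|_{p'}+\|e^{-A'/4}\Lambda\|_{p'}\le Ce^{\epsilon T}.$$

The function $1-\eta^2$ has support independent of $T$, so by (11) it contributes $O(e^{-cu})$ to (10). By Duhamel's formula, the rest of (10) is
$$\mathrm{Tr}\big(\Lambda I'(e^{-uA}I-Ie^{-uA'})\Lambda\big)=-\int_0^u\mathrm{Tr}\big(I'\Lambda e^{-(u-v)A}We^{-vA'}\Lambda\big)\,dv .$$
For $v\ge u/2$, write
$$We^{-vA'}\Lambda=(We^{-A'/4})\,e^{-(v-1/2)A'}\,(e^{-A'/4}\Lambda).$$
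For $v\le u/2$, factor $\Lambda e^{-(u-v)A}W$ in the same way. Hölder's inequality bounds the integrand by $C_\epsilon e^{\epsilon T-cu}$. Integrating in $v$ and halving $c$ proves the lemma. ∎

**Proposition 7.3.** *If $X$ and $X'$ have the same conformal boundary, then $\mathcal I(X)=\mathcal I(X')$.*

*Proof.* Let $C$ be the constant implicit in Lemma 7.1. Split the integral defining $\mathcal M[\theta_T-\theta'_T]$ at $u=1$ and at $u=T/(2C)$.

By Lemma 7.1, the first part is $O(e^{-T})$ and the second is $O(e^{-T/2})$. By Lemma 7.2, the third is $O(e^{\epsilon T-cT/(2C)})$. This tends to zero if we choose $\epsilon<c/(2C)$. The result now follows from (8). ∎

## 8. Proof of Theorem A

**Lemma 8.1.** *If $\Gamma$ is a cocompact Fuchsian group uniformizing $\Sigma$, then $\mathcal I(\Gamma\backslash\mathbb H^3)=\log Z_\Sigma(n)$.*

*Proof.* Here $V_R=0$ and $F_n=Z_\Sigma(n)$. It remains to show that $\|\mathfrak t_n\|=1$.

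The manifold $X\cup M$ collapses onto $\Sigma$. The space $H^1(\Sigma;E)$ carries the cup product $\varpi(a,b)=\int_\Sigma B(a\wedge b)$. By (3), the form $B$ has determinant $\pm1$ in the basis $(v_k)$. Poincaré duality for torsion [Mi, Wi] therefore gives
$$|\tau(X,\mathbf b)|^2=|\det\varpi(b_i,b_j)|.\tag{12}$$

Work on the upper half-plane. Choose a basis $(\psi_i)$ of $H^0(\Sigma,K^n)$ that is orthonormal for (2). Together with the differentials $\overline{\psi_i(\bar z)}$ on the lower half-plane, it forms an orthonormal basis of $H^0(M,K^n)$. Consider the closed $E$-valued forms
$$a_i=\psi_i(z)(w-z)^mdz,\qquad \bar a_i=\overline{\psi_i(z)}(w-\bar z)^md\bar z .$$
By (3), the functionals that (1) associates with our orthonormal basis are $\pm\varpi(a_i,\cdot)$ and $\pm\varpi(\bar a_i,\cdot)$. So the dual basis $\mathbf b$ is, up to signs, the $\varpi$-dual basis of $(a_i,\bar a_i)$.

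By type, $\varpi(a_i,a_j)=\varpi(\bar a_i,\bar a_j)=0$. Moreover,
$$|\varpi(a_i,\bar a_j)|=\Big|\int_\Sigma\psi_i\overline{\psi_j}\,(z-\bar z)^m\,dz\wedge d\bar z\Big|=|\langle\psi_i,\psi_j\rangle|=\delta_{ij}.$$
Thus the matrix of $\varpi$ has determinant of modulus $1$ in this basis, and hence also in the dual basis. By (12), $|\tau(X,\mathbf b)|=1$, so $\|\mathfrak t_n\|=1$. ∎

Now let $X$ be arbitrary, and let $X^c$ be its mirror image, defined by the complex conjugate group. Complex conjugation shows that $\mathcal I(X^c)=\mathcal I(X)$. The conformal boundary of $X\sqcup X^c$ is $M\sqcup\overline M$.

This is also the conformal boundary of the disjoint union of the Fuchsian 3-manifolds of the components of $M$. Proposition 7.3 and Lemma 8.1 give
$$2\,\mathcal I(X)=\log Z_M(n),$$
which is Theorem A. ∎

## 9. Proof of Theorem B

We first check that $\sigma_n$ is locally holomorphic for $n\ge2$. Locally on $\mathcal T_X$, Ahlfors–Bers theory provides a holomorphic family of groups, and a holomorphic family of boundary surfaces with projective structures.

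Each $q_\gamma$ is holomorphic. A $k$-quasiconformal conjugacy is Hölder of exponent $1/k$, so it changes translation lengths by a factor of at most $k$. Since $n>\delta$, the product $F_n$ converges locally uniformly. It is therefore holomorphic and nowhere zero.

The differentials of $C^\bullet(X;E)$ are holomorphic matrices, and they have constant rank by §3. So the cocycles $\mathbf b$ and the families $s^p$ can be chosen holomorphically, and then $\tau(X,\mathbf b)$ is holomorphic.

Restrict the classes $b_i$ to $M$ and represent them by holomorphically varying Čech cocycles of polynomials. Evaluation in the projective charts turns these into holomorphic cocycles on the total space of the family. Thus the $\mathrm{ev}_*b_i$ form a holomorphic frame of the bundle with fibre $H^1(M,K^{1-n})$. By relative Serre duality, the dual frame $(\varphi_i)$ is holomorphic.

Hence $\sigma_n$ is locally holomorphic and nowhere zero, and the same follows for $\sigma_1$. Each $\sigma_n$ is intrinsic to the hyperbolic manifold up to sign, so $\sigma_n^6$ is a global section over $\mathcal T_X$.

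For $n\ge2$, Theorem A says that
$$\|\sigma_n\|_Q^2=e^{-\kappa_nV_R/(3\pi)}.$$
The same holds for $n=1$, since $2\kappa_3-\kappa_4=\kappa_1$. Therefore
$$\|\sigma_n^6\|_Q=e^{-\kappa_nV_R/\pi}=\|s_X^{-\kappa_n}\|,$$
which proves Theorem B. ∎

Two holomorphic isometries between the same line bundles over a connected base differ by a constant. So for a handlebody and $n=1$ we recover the isomorphism of [GM], as stated in §1.3.

## References

[BGV] N. Berline, E. Getzler, M. Vergne, *Heat Kernels and Dirac Operators*, Springer, 1992.

[BM] J. Brüning, X. Ma, *On the gluing formula for the analytic torsion*, Math. Z. 273 (2013), 1085–1117.

[BFK] D. Burghelea, L. Friedlander, T. Kappeler, *Relative torsion*, Commun. Contemp. Math. 3 (2001).

[De] P. Deligne, *Le déterminant de la cohomologie*, Contemp. Math. 67 (1987).

[DP] E. D'Hoker, D. H. Phong, *On determinants of Laplacians on Riemann surfaces*, Comm. Math. Phys. 104 (1986).

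[Ep] C. Epstein, *Envelopes of horospheres and Weingarten surfaces in hyperbolic 3-space*, preprint, 1984.

[EFW] D. Eriksson, G. Freixas i Montplet, R. Wentworth, *Complex Chern–Simons bundles in the relative setting*, arXiv:2109.02033.

[Fr] D. Fried, *Analytic torsion and closed geodesics on hyperbolic manifolds*, Invent. Math. 84 (1986).

[GM] C. Guillarmou, S. Moroianu, *Chern–Simons line bundle on Teichmüller space*, Geom. Topol. 18 (2014); arXiv:1102.1981.

[Ic] T. Ichikawa, *Riemann–Roch isomorphism, Chern–Simons invariant and Liouville action*, arXiv:1411.3058.

[Kr] I. Kra, *Automorphic Forms and Kleinian Groups*, Benjamin, 1972.

[KS] K. Krasnov, J.-M. Schlenker, *On the renormalized volume of hyperbolic 3-manifolds*, Comm. Math. Phys. 279 (2008).

[Le] H. Lee, *Regularized Ray–Singer analytic torsion on odd dimensional convex-cocompact hyperbolic manifolds*, arXiv:2611.20716.

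[MM] Y. Matsushima, S. Murakami, *On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds*, Ann. of Math. 78 (1963).

[MT] A. McIntyre, L. Takhtajan, *Holomorphic factorization of determinants of Laplacians on Riemann surfaces and a higher genus generalization of Kronecker's first limit formula*, Geom. Funct. Anal. 16 (2006); arXiv:math/0410294.

[MTe] A. McIntyre, L.-P. Teo, *Holomorphic factorization of determinants of Laplacians using quasi-Fuchsian uniformization*, Lett. Math. Phys. 83 (2008).

[MP] P. Menal-Ferrer, J. Porti, *Higher dimensional Reidemeister torsion invariants for cusped hyperbolic 3-manifolds*, arXiv:1110.3718.

[Mi] J. Milnor, *A duality theorem for Reidemeister torsion*, Ann. of Math. 76 (1962).

[Mü1] W. Müller, *Analytic torsion and R-torsion for unimodular representations*, J. Amer. Math. Soc. 6 (1993).

[Mü2] W. Müller, *The asymptotics of the Ray–Singer analytic torsion of hyperbolic 3-manifolds*, in *Metric and Differential Geometry*, Progr. Math. 297, 2012.

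[Pa1] J. Park, *Reidemeister torsion, complex volume, and Zograf infinite product*, arXiv:1612.06480.

[Pa2] J. Park, *Reidemeister torsion, complex volume, and Zograf infinite product for hyperbolic 3-manifolds with cusps*, arXiv:1712.08270.

[Sa] P. Sarnak, *Determinants of Laplacians*, Comm. Math. Phys. 110 (1987).

[Su] D. Sullivan, *Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups*, Acta Math. 153 (1984).

[Wa] N. Wallach, *On the Selberg trace formula in the case of compact quotient*, Bull. Amer. Math. Soc. 82 (1976).

[Wi] E. Witten, *On quantum gauge theories in two dimensions*, Comm. Math. Phys. 141 (1991).

[Zo] P. Zograf, *Liouville action on moduli spaces and uniformization of degenerate Riemann surfaces*, Leningrad Math. J. 1 (1990). For the product formula see also [MT, Theorem 1].
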